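# Algebraicity of the elliptic gamma values and Stark invariants of complex cubic fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bergeron, Charollois and García conjectured that certain values of the elliptic gamma function are units in ray class fields of complex cubic fields. We prove that all these values are algebraic. Consequently $\exp\zeta_{\mathfrak f}'(\mathfrak b,0)$ is algebraic for every ray class of every complex cubic field, as Stark's conjecture predicts.

## 1. Introduction

### Setting

Let $K\subset\mathbb C$ be a cubic field not contained in $\mathbb R$, and let $L\subset K$ be a free abelian group of rank 3. Let $\varepsilon\in K$ satisfy $\varepsilon L=L$ and have real conjugate $\rho>1$. Then $\rho|\varepsilon|^2=1$.

Fix a surjective linear form $a:L\to\mathbb Z$, extend it to $K$, and put $b(x)=a(\varepsilon x)$. The forms $a,b$ are independent. Since $K\cap\mathbb R=\mathbb Q$, the group $\Lambda=L\cap\ker a$ is a lattice in $\mathbb C$. Let $\gamma$ generate $\Lambda\cap\ker b$. We choose its sign so that
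$$\operatorname{Im}(x/\gamma)=\beta\,(\rho\,a(x)-b(x)),\qquad \beta>0. \tag{1}$$
To see that this is possible, extend the left side to $K\otimes\mathbb R=\mathbb R\times\mathbb C$. It vanishes at $\gamma$, so it is a combination of $a$ and $b$. It also vanishes at $(1,0)$, where $b=\rho a\ne0$.

Write $\mathbf e(t)=e^{2\pi it}$. The elliptic gamma function of the pair $(a,b)$ [FHRZ] is
$$\Gamma_0(z)=\Gamma_0(z;L)=\frac{\prod_{a(x)>0\ge b(x)}\bigl(1-\mathbf e((x-z)/\gamma)\bigr)}{\prod_{b(x)>0\ge a(x)}\bigl(1-\mathbf e((z-x)/\gamma)\bigr)},$$
where $x$ runs over $L/\mathbb Z\gamma$. The products converge by (1). Choose $\tau,\sigma$ in the upper half-plane with
$$\Lambda=\gamma(\mathbb Z+\mathbb Z\tau),\qquad \varepsilon^{-1}\Lambda=\gamma(\mathbb Z+\mathbb Z\sigma).$$

### Known results

Let $\mathfrak f$ be an ideal whose narrow ray class field is totally complex. Let $\mathfrak b$ be an integral ideal prime to $\mathfrak f$, and let $\mathfrak a$ have odd prime norm not dividing $\mathrm N\mathfrak f$. Put $L=\mathfrak f\mathfrak b^{-1}$, and let $\varepsilon$ be the generator with $\rho>1$ of the units congruent to 1 modulo $\mathfrak f$.

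Bergeron, Charollois and García [BCG, §2.2] construct "admissible" elements $h\in 1+L$. To each they attach a form $a$ for which $h\in\mathbb Q\gamma$ and $\mathfrak a^{-1}L=L+\mathbb Z\gamma/\mathrm N\mathfrak a$. They define
$$\mathbf\Gamma_{\mathfrak a,h}(L)=\Gamma_0(h;\mathfrak a^{-1}L)\big/\Gamma_0(h;L)^{\mathrm N\mathfrak a}$$
and prove the following limit formula for the partial zeta functions of narrow ray classes:
$$\zeta'_{\mathfrak f}(\mathfrak{ab},0)-\mathrm N\mathfrak a\cdot\zeta'_{\mathfrak f}(\mathfrak b,0)=\log|\mathbf\Gamma_{\mathfrak a,h}(L)|^2. \tag{2}$$
For $\mathfrak a$ prime to 6, they conjecture that $\mathbf\Gamma_{\mathfrak a,h}(L)$ is a unit of the ray class field and obeys a reciprocity law.

Gray [G] proved that this number is independent of $h$ for all but finitely many $\mathfrak a$, and Zhang [Z] proved independence in general. Zhang also proved Stark's rank one conjecture for extensions of $K$ contained in $K\mathbb Q^{\rm ab}$. In such cases this gives the algebraicity of the absolute value $|\mathbf\Gamma_{\mathfrak a,h}(L)|$. The algebraicity of the numbers themselves has remained open, as has that of their absolute values for general $\mathfrak f$; see [G, M, Z]. For real quadratic fields, the algebraicity of Stark invariants was proved by Radchenko and Wheeler [RW].

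### New results

**Theorem A.** For any $K,L,\varepsilon,a$ as in the setting above, and any $h\in\mathbb Q\gamma$ with $(\varepsilon-1)h\in L$, the number
$$\mathbf e\Bigl(\frac{\sigma-\tau}{24}\Bigr)\,\Gamma_0(h)$$
is algebraic and nonzero.

**Theorem B.** Let $K$ be any complex cubic field.

1. All the numbers $\mathbf\Gamma_{\mathfrak a,h}(L)$ are algebraic.
2. For every modulus $\mathfrak f$ and every narrow ray class $\mathfrak b$, the number $\exp\zeta'_{\mathfrak f}(\mathfrak b,0)$ is algebraic.
3. If $\chi$ is a primitive ray class character of $K$ ramified at the real place, then $L'(0,\chi)$ is a nonzero $\overline{\mathbb Q}$-linear combination of logarithms of algebraic numbers. In particular it is transcendental.

We do not prove that these numbers are units, that they lie in the ray class field, or the reciprocity law.

### Method

Our argument has parallels with Kopp's limit formula [K]. Kopp places a Stark invariant in a family of zeta functions whose kernel, following Zwegers, is a difference of two walls. The family becomes arithmetic when one wall is a unit translate of the other. He evaluates it by moving a contour, with poles cancelling between the two walls, and he splits $\varepsilon^k$ into $k$ steps by additivity in the walls.

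We use a similar series (4) for a cubic lattice and move its two walls independently. A contour shift then gives an orthogonality relation among the special values. Turning an integral identity into a finite sum over the fixed points of a unit, and then proving rigidity, is the strategy of [RW]. Our sum involves the fixed points of both $\varepsilon$ and $-\varepsilon$. It is modelled on the inversion formula of Spiridonov and Warnaar [SW] for the kernel $\Gamma(u\pm x\pm y)$. Our rigidity argument is different from those of [RW]: it uses the fact that the order of vanishing of a determinant is rational.

## 2. The two-wall gamma function

Let $[t]$ be the Weierstrass sigma function of $\Lambda$. It is odd, $[t]\sim t$ at $0$, and
$$[t+\lambda]=\exp\bigl(\pi i\,\omega(\lambda)+\kappa(\lambda)(t+\lambda/2)\bigr)[t]\qquad(\lambda\in\Lambda). \tag{3}$$
Here $\kappa$ is additive, and $\omega$ is the quadratic form $j^2+jk+k^2$ in a basis of $\Lambda$. A sign $\pm$ inside a sigma or gamma function denotes the product over both signs.

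Fix $\eta\in L$ with $a(\eta)=1$. Let $\mathcal W=\mathbb C\times\mathbb Z\times\mathbb Z\times\Lambda$. For $y=(z,m,n,\lambda)\in\mathcal W$ put
$$y'=z+m\eta,\qquad y''=\varepsilon z+n\eta+\lambda,\qquad \bar y=z\bmod L.$$
We call $\bar y\in\mathbb C/L$ the *class* of $y$. Put
$$e_1=(0,1,0,0),\quad e_2=(0,0,1,0),\quad d=e_1+e_2,\quad \Pi=\{y:y',y''\in\Lambda\}.$$
Thus $\Pi$ consists of the points $(x,-a(x),-b(x),\lambda)$ with $x\in L$ and $\lambda\in\Lambda$. The points of class $0$ form the group $\mathcal W_0=\Pi\oplus\mathbb Ze_1\oplus\mathbb Ze_2$.

Orders and residues of functions on $\mathcal W$ are taken in the variable $z$. A *polynomial* on $\mathcal W$ is a complex polynomial in $z,m,n$ and the two coordinates of $\lambda$. Let $H(j)=1$ for $j>0$ and $H(j)=0$ otherwise.

Define $(t)_m$ for $m\in\mathbb Z$ by $(t)_0=1$ and $(t)_{m+1}=[t+m\eta](t)_m$. Set
$$\Gamma_1(y)=\Gamma_0(z)\,\frac{(z)_m}{(\varepsilon z+\lambda)_n}.$$

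**Lemma 1.** There is a polynomial $Q(z,\lambda)$ such that $\Gamma=e^{-Q}\Gamma_1$ has the following properties.

(a) $\Gamma(y+e_1)=[y']\,\Gamma(y)$ and $\Gamma(y+e_2)=\Gamma(y)/[y'']$.

(b) All zeros and poles lie in $\mathcal W_0$. The order at $y\in\mathcal W_0$ is $H(a(y'))-H(a(y''))$.

(c) $\Gamma(y)\Gamma(d-y)=(-1)^{m+n}$.

(d) For each $\varpi\in\Pi$ there is a polynomial $Q_\varpi$ of total degree at most 2 with $\Gamma(y+\varpi)=e^{Q_\varpi(y)}\Gamma(y)$.

*Proof.* Properties (a) and (b) follow from the definitions, whatever $Q(z,\lambda)$ is. Differentiating the products shows that $\partial_z^3\log\Gamma_1$ is the two-wall series
$$\Phi(y)=\sum_{x\in L/\mathbb Z\gamma}\bigl(H(a(x)+m)-H(b(x)+n)\bigr)\sum_{k\in\mathbb Z}\frac{2}{(z-x-k\gamma)^3}. \tag{4}$$
The inner sum decays exponentially in $|\operatorname{Im}(x/\gamma)|$, so the outer sum converges absolutely by (1). Translating $x$ shows that $\Phi$ is $\Pi$-periodic. Replacing $x$ by $-x$ and using $H(1-j)=1-H(j)$ gives $\Phi(d-y)=\Phi(y)$.

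Consider $\Gamma_1(y+\varpi)/\Gamma_1(y)$. For $m=n=0$ and $\lambda=0$, it is the exponential of a polynomial of degree at most 2 in $z$, because $\Phi$ is periodic. For $m=n=0$, the variable $\lambda$ enters only through a fixed number of sigma factors. By (3), the exponent then has degree at most 2 in $(z,\lambda)$. Finally, increasing $m$ or $n$ by one multiplies the quotient by $[y'+\varpi']/[y']$ or $[y'']/[y''+\varpi'']$. These are exponentials of affine functions. This proves (d) for $\Gamma_1$.

By (a), the product $\Gamma_1(y)\Gamma_1(d-y)$ changes sign when $m$ or $n$ increases by one. At $m=n=0$ it equals $\Gamma_0(z)\Gamma_0(-z)[z]/[\varepsilon z+\lambda]$. For $\lambda=0$ this function is even and its logarithm has third derivative zero. So by (3) it equals $e^{2Q(z,\lambda)}$ for all $\lambda$, where $Q$ is an even polynomial of degree at most 2. This choice of $Q$ gives (c) and preserves (d). ∎

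Call a finite family $(w_i)$ in $\mathcal W$ *balanced* if the multisets $\{w_i'\}$ and $\{w_i''\}$ coincide. For such a family define
$$\Gamma^*(w_i)=\prod_i\Gamma(w_i+kd)\qquad(k\gg0).$$
By (a) and (b), this is finite, nonzero and independent of large $k$. Call $w$ *safe* if $\bar w\ne0$, or if $\bar w=0$ and $a(w'),a(w'')\ge1$. If every $w_i$ is safe, we may take $k=0$.

**Lemma 2.** Let $(w_i)$ be balanced, with exactly $r$ members of class $0$. Then $\Gamma^*(w_i)\,\Gamma^*(-w_i)=\pm\varepsilon^{-r}$. The sign is $+$ if $\sum w_i\in2\mathcal W$.

*Proof.* Add a small $\zeta$ to the $z$-coordinate of each $w_i$. By (a) and (c), the product $\prod_i\Gamma(kd+w_i)\Gamma(kd-w_i)$ becomes
$$\prod_i(-1)^{m_i+n_i}\prod_{|j|<k}\frac{[w_i'+j\eta+\zeta]}{[w_i''+j\eta+\varepsilon\zeta]}.$$
Since the family is balanced, we may replace $w_i''$ by $w_i'$. As $\zeta\to0$, each $w_i'\in L$ contributes one factor $\varepsilon^{-1}$, and all other quotients tend to 1. ∎

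**Lemma 3.** If $v_1+\dots+v_4=(l+2)d$ with $l\in\mathbb Z$, then $([y'']/[y'])^{2l}\prod_i\Gamma(v_i\pm y)$ is $\Pi$-periodic in $y$.

*Proof.* Under $y\mapsto y+\varpi$, the product $\prod_i\Gamma(v_i\pm y)$ is multiplied by
$$\exp\sum_i\bigl(Q_\varpi(v_i+y)-Q_\varpi(v_i-y-\varpi)\bigr).$$
Each summand is the same affine function of $v_i$, so the multiplier depends only on $\sum v_i$. We may therefore take $(v_i)=(0,0,d,(l+1)d)$. For $l=0$ the product is 1 by (c). Increasing $l$ by one multiplies it by $[s\pm y']/[s\pm y'']$ with $s=(l+1)\eta$. Since $[s\pm t]/[t]^2$ is elliptic in $t$, the lemma follows. ∎

Now put
$$G_\pm=\{c\in\mathbb C/L:\varepsilon c=\pm c\},\qquad D_\pm=\{y\in\mathcal W:y''=\pm y'\}.$$
The groups $G_\pm$ are finite subgroups of $K/L$, with
$$|G_+|=(\rho-1)|1-\varepsilon|^2,\qquad |G_-|=(\rho+1)|1+\varepsilon|^2. \tag{5}$$
Every $c\in G_\pm$ has lifts to $D_\pm$. Modulo $\Pi$, these lifts form a single orbit under translation by $e_1\pm e_2$. A point $y$ is $\Pi$-equivalent to a point of $D_\pm$ exactly when $y'\mp y''\in\Lambda$.

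## 3. A finite orthogonality relation

**In §§3–4 we assume $(\varepsilon-1)L\subset2L$.** Then $T:=G_+\cap G_-$ equals $\frac12L/L$.

If $(v_i)$ is balanced and $y\in D_+\cup D_-$, then the family $(v_i\pm y)$ is balanced.

**Lemma 4.** Let $(v_1,\dots,v_4)$ be balanced with sum $0$. For $y\in D_+\cup D_-$, the value $\Gamma^*(v_i\pm y)$ depends only on $\bar y$.

*Proof.* Take $k$ large, $l=4k-2$ and $s\in\mathbb C\setminus K$. By Lemma 3,
$$F(y)=\Bigl(\frac{[s\pm y'']}{[s\pm y']}\Bigr)^{l}\prod_i\Gamma(v_i+kd\pm y)$$
is $\Pi$-periodic. At any given point of $D_+\cup D_-$, it equals $\Gamma^*(v_i\pm y)$ once $k$ is large. We have $F(y+e_1)=R(y')F(y)$ and $F(y+e_2)=F(y)/R(y'')$, where
$$R(t)=\frac{E(t)}{E(-t-\eta)},\qquad E(t)=\Bigl(\frac{[s+t]}{[s+t+\eta]}\Bigr)^l\prod_i[v_i'+k\eta+t].$$
Comparing two given lifts involves finitely many points $t\in K$. At these, $E$ is finite and nonzero for large $k$.

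Clearly $F(y+d)=F(y)$ for $y\in D_+$. Since $R(t)R(-t-\eta)=1$, also $F(y+e_1-e_2)=F(y)$ for $y\in D_-$.

It remains to compare the two kinds of lift of a class in $T$. Choose a lift $y\in D_+$ with $a(2y')\in\{0,-1\}$. In the first case $y$ is $\Pi$-equivalent to a point of $D_-$. In the second case $y+e_2$ is, and we need $R(y')=1$. By (3),
$$E(t+\lambda)=e^{\kappa(\lambda)(4t+2\eta+2\lambda)}E(t).$$
Taking $t=y'$ and $\lambda=-2y'-\eta$ gives $R(y')=1$. ∎

For each pair $\pm c$ in $G_+\cup G_-$, choose one lift of $c$. Take it in $D_+$ if $c\in G_+$, and in $D_-$ otherwise. Let $X$ be the set of these lifts. Define weights
$$\mu(c)=\frac{\mathbf 1_{G_+}(c)}{1-\varepsilon}-\frac{\mathbf 1_{G_-}(c)}{1+\varepsilon},\qquad \nu(x)=\sum_{c\in\{\bar x,-\bar x\}}\mu(c).$$
The last sum has one term if $\bar x\in T$. For $u\in D_+$ define a square matrix by
$$W_u(x,y)=\Gamma^*(u\pm x\pm y)\qquad(x,y\in X).$$

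**Proposition 5.** If $4\bar u\ne0$ and $x\ne\tilde x$ in $X$, then
$$\sum_{y\in X}\nu(y)\,W_u(x,y)\,W_{-u}(\tilde x,y)=0.$$

*Proof.* Let $(v_1,\dots,v_4)=(u+x,\,u-x,\,-u+\tilde x,\,-u-\tilde x)$. Write $B^*(c)$ for the value in Lemma 4 at the class $c$. It is even in $c$, so we must show that
$$\sum_c\mu(c)B^*(c)=0. \tag{6}$$
The hypotheses give $\bar v_i+\bar v_j\ne0$ for $i\ne j$.

**Step 1: adjusting the parameters.** Each of the pairs $(v_1,v_2)$ and $(v_3,v_4)$ is of one of two kinds.

- Both members lie in $D_+$. Then adding $d$ to either member does not change $B^*$.
- The pair $(v,w)$ satisfies $v'=w''$ and $v''=w'$, and neither class lies in $G_+\cup G_-$. This is the case when $\bar x$, respectively the class of $\tilde x$, lies outside $G_+$, because $\bar u\notin T$. Replacing $(v,w)$ by $(v+e_1,w+e_2)$ multiplies $B^*$ by $[v'\pm y']/[w''\pm y'']=1$.

These moves are reversible. They preserve the kind of each pair and all the classes, and each adds $d$ to $\sum v_i$. Since $\bar v_1+\bar v_2=2\bar u\notin T$, some $\bar v_i$ lies outside $T$. So we can arrange that
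$$v_1+\dots+v_4=3d,$$
while adding as large a multiple of $d$ as we wish to every $v_i$ with $\bar v_i\in T$. The size of that multiple is fixed in Step 4.

**Step 2: a difference identity.** Write $p=y'$ and $q=y''$. Define
$$B_1(y)=\prod_i\Gamma(v_i+y)\Gamma(v_i-y),\qquad J_1(y)=\frac{B_1(y)\,[2q]}{[p-q][p+q]},$$
$$B_2(y)=\prod_i\Gamma(v_i+y-d)\Gamma(v_i-y),\qquad J_2(y)=\frac{B_2(y)\,[2p-\eta]}{[p-q][p+q-\eta]}.$$
Put $C(y)=\prod_i\Gamma(v_i+y-e_1)\Gamma(v_i-y)$ and $A(t)=\prod_i[t+v_i'-\eta]$. Since $(v_i)$ is balanced, Lemma 1(a) gives
$$\begin{aligned}B_1(y)&=C(y)A(p),&B_1(y-e_1)&=C(y)A(\eta-p),\\ B_2(y)&=C(y)A(q),&B_2(y+e_2)&=C(y)A(-q).\end{aligned}\tag{7}$$

The function $[p]^2[2q]/([q]^2[p-q][p+q])$ is elliptic in both $p$ and $q$. So $J_1$ is $\Pi$-periodic by Lemma 3. Since $\sum v_i'=3\eta$, we have $A(t+\lambda)=e^{\kappa(\lambda)(4t-\eta+2\lambda)}A(t)$. Hence
$$\frac{J_2}{J_1}=\frac{A(q)[2p-\eta][p+q]}{A(p)[2q][p+q-\eta]}$$
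is elliptic in both variables, and $J_2$ is also $\Pi$-periodic.

We claim that
$$J_1(y)-J_1(y-e_1)=J_2(y)-J_2(y+e_2). \tag{8}$$
By (7), it suffices to prove the following identity for independent variables $p,q$:
$$[2q]\left(\frac{A(p)}{[p-q][p+q]}-\frac{A(\eta-p)}{[p-q-\eta][p+q-\eta]}\right)=[2p-\eta]\left(\frac{A(q)}{[p-q][p+q-\eta]}-\frac{A(-q)}{[p-q-\eta][p+q]}\right).$$
Fix a generic $q$. As functions of $p$, all four terms have the same multipliers under $\Lambda$ as $[p-\eta/2]^2$. Both sides are odd under $p\mapsto\eta-p$. Their poles are simple and lie, modulo $\Lambda$, at $p=q,\,-q,\,q+\eta,\,\eta-q$. On both sides the residues there are $A(q),\,-A(-q),\,-A(-q),\,A(q)$.

The difference of the two sides, divided by $[p-\eta/2]^2$, is therefore an odd elliptic function of $p-\eta/2$. It has at most one pole, of order at most 2, and oddness makes that pole at most simple. So it is constant, hence zero. This proves (8).

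**Step 3: shifting the contour.** Define the *height*
$$\operatorname{ht}(y)=\beta^{-1}\operatorname{Im}(z/\gamma)+\rho m-n.$$
It vanishes on $\Pi$ by (1). Also $\operatorname{ht}(e_1)=\rho$ and $\operatorname{ht}(e_2)=-1$. By Lemma 1(b), every pole of $\Gamma$ has negative height.

The quotient $\mathcal W/\Pi$ is a finite union of cylinders $\mathbb C/\mathbb Z\gamma$. The level sets of the height are finite unions of circles, and each bounded range of heights contains finitely many poles of $J_1$ and $J_2$. For a class $c$ and $r\in\mathbb R$, put
$$S_c(r)=\sum_{\substack{\bar y=c\\ r-\rho<\operatorname{ht}y\le r}}\operatorname{Res}_yJ_1-\sum_{\substack{\bar y=c\\ r-1<\operatorname{ht}y\le r}}\operatorname{Res}_yJ_2,$$
with $y$ running over $\mathcal W/\Pi$. Only the finitely many classes in $G_+\cup G_-\cup\{\pm\bar v_i\}$ contain poles.

Integrate (8) against $dz$ over a generic level set $\operatorname{ht}=r$. The residue theorem gives $\sum_cS_c(r)=0$. Next, sum the residues of (8) over the points of class $c$ with height in $(r_1,r_2]$. This gives $S_c(r_1)=S_c(r_2)$. So $S_c=S_c(r)$ is independent of $r$, and
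$$\sum_cS_c=0. \tag{9}$$

**Step 4: evaluating $S_c$.** For each $c$, we choose $r$ so that the following hold for all $y$ of class $c$ with $|\operatorname{ht}y-r|\le\rho$.

(i) Every point $v_i\pm y$ of class $0$ has height at least $\rho$.

(ii) If $y\in D_+\cup D_-$, then every point $v_i\pm y$ is safe.

Suppose $c\notin T$. At most one of $c,-c$ occurs among the $\bar v_i$. So (i) holds for $r\gg0$ or for $r\ll0$. If $y\in D_+\cup D_-$ and $v_i\pm y$ has class $0$, then Step 1 shows that $v_i\in D_+$. Hence $c\in G_+\setminus T$ and $y\in D_+$. Thus $v_i\pm y\equiv jd\pmod\Pi$ for some $j$, and (i) forces $j\ge1$. This gives (ii).

Suppose $c\in T$, and take $r=0$. Condition (ii) concerns finitely many $y$ modulo $\Pi$. Both conditions therefore hold if the multiple of $d$ in Step 1 is large enough. We fix that multiple first, and then choose $r$ for the classes outside $T$.

By (i), the functions $C,B_1,B_2$ are holomorphic at the points under consideration. So only the sigma functions in the denominators of $J_1$ and $J_2$ produce poles. Write $y_\pm$ for lifts of $c$ to $D_\pm$ in this range of heights. By (ii) and (7),
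$$B_1(y_+)=B_1(y_-)=B_2(y_+)=B_2(y_-+e_2)=B^*(c),$$
whenever these lifts exist. The residues are
$$\operatorname{Res}_{y_+}J_1=\operatorname{Res}_{y_+}J_2=\frac{B^*(c)}{1-\varepsilon},\qquad \operatorname{Res}_{y_-}J_1=-\frac{B^*(c)}{1+\varepsilon},\qquad \operatorname{Res}_{y_-+e_2}J_2=\frac{B^*(c)}{1+\varepsilon},$$
provided the two kinds of pole do not coincide modulo $\Pi$. If they coincide, the numerator $[2q]$ or $[2p-\eta]$ vanishes too. The residue of $J_1$, respectively $J_2$, is then $B^*(c)$ times
$$\frac{2\varepsilon}{1-\varepsilon^2}=\frac1{1-\varepsilon}-\frac1{1+\varepsilon},\qquad\text{respectively}\qquad \frac{2}{1-\varepsilon^2}=\frac1{1-\varepsilon}+\frac1{1+\varepsilon}.$$
So in every case the two contributions add.

It follows that $S_c$ receives $B^*(c)/(1-\varepsilon)$ from each $y_+$ with height in $(r-\rho,r-1]$. It receives $-B^*(c)/(1+\varepsilon)$ from each $y_-$ with height in $(r-\rho,r+1]$. These intervals have lengths $\operatorname{ht}(e_1+e_2)$ and $\operatorname{ht}(e_1-e_2)$. So, modulo $\Pi$, there is exactly one such $y_\pm$ if $c\in G_\pm$, and none otherwise. Thus $S_c=\mu(c)B^*(c)$, and (9) is (6). ∎

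## 4. The inverse matrix and rigidity

Keep the assumption $4\bar u\neq0$. For $x,y\in X$, let $\delta(x,y)$ be the number of $c\in G_+$ with $\bar x\in\{\pm c\}$ and $\bar y\in\{\pm(\bar u+c)\}$.

**Proposition 6.** The matrix $W_u$ is invertible, and
$$W_u(x,y)\cdot(W_u^{-1})(y,x)=P(x,y):=\frac\varepsilon4\,\nu(x)\nu(y)+\frac{\delta(x,y)}{1-\varepsilon}. \tag{10}$$

*Proof.* By Lemma 2, $W_u(x,y)W_{-u}(x,y)=\varepsilon^{-r}$, where $r$ counts the choices of signs with $\bar u\pm\bar x\pm\bar y=0$.

If $r=0$, then $\delta(x,y)=0$. If $r>0$, then $\bar x,\bar y\in G_+$, at most one of them lies in $T$, and $\delta(x,y)=1$. There are then two cases.

- Neither class lies in $T$. Then $r=1$ and $\nu(x)\nu(y)=4/(1-\varepsilon)^2$.
- One class lies in $T$. Then $r=2$ and $\nu(x)\nu(y)=4\varepsilon/((1-\varepsilon)(1-\varepsilon^2))$.

In all cases $\frac\varepsilon4\nu(x)\nu(y)(\varepsilon^{-r}-1)=\delta(x,y)/(1-\varepsilon)$. Setting
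$$V(y,x)=\tfrac\varepsilon4\,\nu(x)\nu(y)\,W_{-u}(x,y),$$
we obtain $W_u(x,y)V(y,x)=P(x,y)$.

By Proposition 5, the matrix $W_uV$ is diagonal. Its diagonal entries are the row sums of $P$. The complex conjugate of $\varepsilon$ is $(\rho\varepsilon)^{-1}$, so (5) gives
$$\sum_y\nu(y)=\frac{|G_+|}{1-\varepsilon}-\frac{|G_-|}{1+\varepsilon}=-\frac{2(1+\varepsilon)}{\varepsilon}.$$
Therefore
$$\sum_yP(x,y)=\sum_{c\in\{\pm\bar x\}}\Bigl(\frac{\mathbf 1_{G_+}(c)}{1-\varepsilon}-\frac{1+\varepsilon}2\mu(c)\Bigr)=\sum_{c\in\{\pm\bar x\}}\frac{\mathbf 1_{G_+}(c)+\mathbf 1_{G_-}(c)}2=1.$$
So $V=W_u^{-1}$. ∎

Let $\mathcal A=\mathbb C^\times/\overline{\mathbb Q}^\times$, written additively. It is a $\mathbb Q$-vector space. Write $\langle w\rangle$ for the image of $w\in\mathbb C^\times$.

**Lemma 7.** Let $W$ be an invertible complex matrix with nonzero entries. Suppose that all the numbers $P_{xy}=W_{xy}(W^{-1})_{yx}$ lie in $K$. If $\ell:K\to\mathbb Q$ is $\mathbb Q$-linear and $\ell(1)=0$, then
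$$\sum_{x,y}\ell(P_{xy})\,\langle W_{xy}\rangle=0.$$

*Proof.* Choose an integer $M>0$ such that every $M\ell(P_{xy})$ is an integer. Put $Z=\prod W_{xy}^{M\ell(P_{xy})}$, and suppose that $Z$ is transcendental.

Extend $Z$ to a transcendence basis of the field generated over $\overline{\mathbb Q}$ by the entries of $W$. Let $k$ be an algebraic closure of the field generated by the other basis elements. The field of Puiseux series in $Z$ over $k$ is algebraically closed. So we may regard the entries as such series, by an embedding that fixes $\overline{\mathbb Q}$ and $Z$. Jacobi's formula reads
$$\frac{\partial_Z\det W}{\det W}=\sum_{x,y}P_{xy}\frac{\partial_ZW_{xy}}{W_{xy}}.$$
The coefficient of $Z^{-1}$ gives $\operatorname{ord}\det W=\sum P_{xy}\operatorname{ord}W_{xy}$. All these orders are rational. Applying $M\ell$ gives $0=\operatorname{ord}Z=1$, a contradiction. ∎

## 5. Vanishing of the constant terms

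The entries of $W_u$ depend on the chosen lifts. We now extract from them a function of the classes alone. In this section $\varepsilon$ is again arbitrary.

Let $\mathcal W_K=K\times\mathbb Z\times\mathbb Z\times\Lambda$, which lies in $\mathcal W_0\otimes\mathbb Q$. Let $\theta(t)\in\mathcal A$ be the image of the leading Taylor coefficient of the sigma function at $t$. Define $U:K\to\mathcal A$ by
$$U(t)=0\quad\text{for }0\le a(t)<1,\qquad U(t+\eta)=U(t)+\theta(t).$$
For $y\in\mathcal W_K$, let $\Gamma^\flat(y)$ be the leading Laurent coefficient of $\Gamma$ at $y$. Put
$$g(y)=\langle\Gamma^\flat(y)\rangle-U(y')+U(y'').$$
Since $\varepsilon$ is algebraic, Lemma 1(a) shows that $g$ is invariant under $e_1$ and $e_2$. In a balanced family the terms $U$ cancel, so
$$\langle\Gamma^*(w_i)\rangle=\sum_ig(w_i)=\sum_i\langle\Gamma^\flat(w_i)\rangle. \tag{11}$$

**Lemma 8.** For each $c\in K/L$, there is a unique polynomial map $g_c:\mathcal W_0\otimes\mathbb Q\to\mathcal A$ that agrees with $g$ on the points of class $c$.

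*Proof.* These points form a coset of $\mathcal W_0\cong\mathbb Z^7$, which gives uniqueness. For existence, it suffices that the differences of $g$ along generators of $\mathcal W_0$ are polynomial on this coset. The differences along $e_1$ and $e_2$ vanish.

For $\lambda\in\Lambda$ and $j=\lfloor a(t)\rfloor$, formula (3) gives
$$U(t+\lambda)-U(t)=\bigl\langle\exp\bigl(\kappa(\lambda)\,(j(t+\lambda/2)-j(j+1)\eta/2)\bigr)\bigr\rangle.$$
Here $j$ is an affine function of $t$ on each coset of $L$. The map $w\mapsto\langle e^w\rangle$ is $\mathbb Q$-linear. Together with Lemma 1(d), this shows that $g(y+\varpi)-g(y)$ is polynomial on the coset for every $\varpi\in\Pi$. ∎

Define $f:K/L\to\mathcal A$ by $f(c)=g_c(0)$. We will use the following *scaling principle*. Let $w_i\in\mathcal W_K$ and $r_i\in\mathbb Q$, and let $M>0$ annihilate all the classes $\bar w_i$. For $N\equiv1\pmod M$, the sum $\sum r_i\,g(Nw_i)$ is a polynomial in $N$, with constant term $\sum r_i\,f(\bar w_i)$.

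For example, a single point $w\in D_+$ is a balanced family. Lemma 2 and (11) give $g(Nw)+g(-Nw)=0$. Hence
$$f(-c)=-f(c)\qquad(c\in G_+). \tag{12}$$

**Proposition 9.** If $(\varepsilon-1)L\subset2L$, then $f$ vanishes on $2G_+$.

*Proof.* We first check that $1$, $\varepsilon/(1+\varepsilon)^2$ and $1/(1-\varepsilon)$ are linearly independent over $\mathbb Q$. Put $\xi=(1-\varepsilon)/(1+\varepsilon)$. The three numbers are
$$1,\qquad(1-\xi^2)/4,\qquad(1+\xi^{-1})/2.$$
So we need $1,\xi,\xi^3$ to be independent, which holds if $\operatorname{Tr}\xi\ne0$. Since $\varepsilon=(1-\xi)/(1+\xi)$ has norm 1, we have $\operatorname{Tr}\xi=-\mathrm N\xi\ne0$.

We can therefore choose a $\mathbb Q$-linear map $\ell:K\to\mathbb Q$ with
$$\ell(1)=0,\qquad\ell\Bigl(\frac{\varepsilon}{(1+\varepsilon)^2}\Bigr)=0,\qquad\ell\Bigl(\frac1{1-\varepsilon}\Bigr)=1.$$

Let $u\in D_+$ with $4\bar u\ne0$. Replace $u$ by $Nu$ and each $x\in X$ by $Nx$, where $N\equiv1$ modulo $|G_+||G_-|$. The classes do not change, so neither does $P$. Apply Proposition 6 and Lemma 7 for each such $N$. By (11) and the scaling principle,
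$$\sum_{x,y\in X}\ell(P(x,y))\sum_{\pm,\pm}f(\bar u\pm\bar x\pm\bar y)=0.$$
Now substitute (10). The sum over $G_-\times G_-$ has coefficient $\ell(\varepsilon/(1+\varepsilon)^2)=0$. What remains is
$$\begin{aligned}0={}&\ell\Bigl(\frac{\varepsilon}{(1-\varepsilon)^2}\Bigr)\sum_{c_1,c_2\in G_+}f(\bar u+c_1+c_2)-2\,\ell\Bigl(\frac{\varepsilon}{1-\varepsilon^2}\Bigr)\sum_{c_1\in G_+,\;c_2\in G_-}f(\bar u+c_1+c_2)\\&+\sum_{c\in G_+}\bigl(f(2\bar u+2c)+f(-2c)+f(0)\bigr)+|G_+|\,f(2\bar u).\end{aligned}$$
Since $\bar u\in G_+$, translating the summation variable shows that each sum is independent of $\bar u$. So $f(2\bar u)$ takes the same value for all $\bar u\in G_+$ with $4\bar u\ne0$. Replacing $\bar u$ by $-\bar u$ and using (12) shows that this value is $0$. If instead $4\bar u=0$, then $f(2\bar u)=0$ directly by (12). ∎

**Proposition 10.** For every $\varepsilon$, the function $f$ vanishes on $G_+$.

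*Proof.* Let $c\in G_+$. Choose $k\ge1$ such that $(\varepsilon^k-1)L\subset2L$ and $\varepsilon^k$ fixes some half of $c$. Use a superscript $(k)$ for the objects built from $\varepsilon^k$ with the same $L,a,\eta$. By Proposition 9, $f^{(k)}(c)=0$.

Differentiating (4) gives
$$\partial_z^4\log\Gamma_0(z)=-6\sum_{x\in L}\frac{H(a(x))-H(a(\varepsilon x))}{(z-x)^4}.$$
This converges absolutely, because by (1) only $O(R^3)$ points with $|x|\le R$ contribute. The walls telescope, so $\Gamma_0^{(k)}(z)$ and $\prod_{j=0}^{k-1}\Gamma_0(\varepsilon^jz)$ have logarithms with the same fourth derivative. Hence, for some polynomial $Q_1$,
$$\Gamma^{(k)}(z,0,n,\lambda)=e^{Q_1(z,\lambda)}\prod_{j=0}^{k-1}\Gamma(w_j),$$
where $w_j=(\varepsilon^jz,0,0,0)$ for $j<k-1$ and $w_{k-1}=(\varepsilon^{k-1}z,0,n,\lambda)$.

Take $z$ in the class $c$, and choose $n,\lambda$ with $\varepsilon^kz+n\eta+\lambda=z$. The point on the left then lies in $D_+^{(k)}$. The family $(w_j)$ is balanced, and all its members have class $c$. Leading coefficients satisfy the displayed identity up to a power of $\varepsilon$. So (11) and the scaling principle give
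$$f^{(k)}(c)=\langle e^{Q_1(0,0)}\rangle+k\,f(c).$$
The same identity holds with $0$ in place of $c$, and $f(0)=f^{(k)}(0)=0$ by (12). Thus the first term on the right vanishes, and $f(c)=0$. ∎

## 6. Proofs of the theorems

**Proof of Theorem A.** We have $a(h)=b(h)=0$. So $\Gamma_0(h)$ is finite and nonzero, and $\lambda=(1-\varepsilon)h$ lies in $\Lambda$. The point $w=(h,0,0,\lambda)$ lies in $D_+$.

The function $\Gamma_0$ has period $\gamma$. So for $N\equiv1$ modulo the denominator of $h/\gamma$,
$$\Gamma(Nw)=e^{-Q(Nh,N\lambda)}\,\Gamma_0(h).$$
Taking constant terms and using Proposition 10 gives $\langle\Gamma_0(h)\rangle=\langle e^{Q(0,0)}\rangle$. This also holds for $h=0$. Hence $\Gamma_0(h)/\Gamma_0(0)$ is algebraic.

In the product for $\Gamma_0(0)$, the factors with $a(x)b(x)\ne0$ cancel under $x\mapsto-x$. This leaves
$$\Gamma_0(0)=\prod_{j\ge1}\frac{1-\mathbf e(j\sigma)}{1-\mathbf e(j\tau)}.$$
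Since $\mathbb Z+\mathbb Z\tau=\varepsilon(\mathbb Z+\mathbb Z\sigma)$, the modular discriminant satisfies $\Delta(\sigma)=\varepsilon^{12}\Delta(\tau)$. So $\Gamma_0(0)^{24}=\varepsilon^{12}\,\mathbf e(\tau-\sigma)$, and the theorem follows. ∎

**Proof of Theorem B.** (1) We have $(\varepsilon-1)h\in L$, because $h\in1+L$ and $\varepsilon-1\in\mathfrak f\subset L$. Apply Theorem A to $L$ and to $\mathfrak a^{-1}L=L+\mathbb Z\gamma/\mathrm N\mathfrak a$. For the second lattice, $\gamma,\tau,\sigma$ become $\gamma/\mathrm N\mathfrak a$, $\mathrm N\mathfrak a\cdot\tau$ and $\mathrm N\mathfrak a\cdot\sigma$. The exponential factors therefore cancel in $\mathbf\Gamma_{\mathfrak a,h}(L)$.

(2) Suppose first that the narrow ray class field is totally complex. By Chebotarev's theorem, choose a prime $\mathfrak a$ of degree one and large norm in the trivial narrow ray class. Then the limit formula (2) reads
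$$(1-\mathrm N\mathfrak a)\,\zeta'_{\mathfrak f}(\mathfrak b,0)=\log|\mathbf\Gamma_{\mathfrak a,h}(L)|^2,$$
and the claim follows from part (1).

Otherwise both infinite places of $K$ split in the narrow ray class field. Then every $L$-function modulo $\mathfrak f$ vanishes to order at least 2 at $s=0$, except $\zeta_K$ when $\mathfrak f=(1)$. So $\zeta'_{\mathfrak f}(\mathfrak b,0)$ is either zero or, by the class number formula, a rational multiple of the logarithm of a fundamental unit.

(3) By the functional equation, $L(s,\chi)$ has a simple zero at $s=0$. Also $L'(0,\chi)=\sum_{\mathfrak b}\chi(\mathfrak b)\,\zeta'_{\mathfrak f}(\mathfrak b,0)$, where $\mathfrak f$ is the finite part of the conductor. Part (2) gives the first assertion. By Baker's theorem [B], a nonzero $\overline{\mathbb Q}$-linear combination of logarithms of algebraic numbers is transcendental. ∎
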